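\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Peakon resolution for the Novikov equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long-time behavior of every conservative solution of the Novikov equation with data in $H^1\cap W^{1,4}$, with no smallness or sign hypothesis. To the right of any ray of positive speed, the solution approaches in $H^1$ a finite sum of peakons and antipeakons. Their speeds are the real parts of the eigenvalues of an explicit operator. Under a mild summability condition, which holds whenever the momentum density is a finite measure, these waves carry all the energy. We show by an example that this can fail in the whole energy space. For non-negative momentum density we obtain a complete resolution into peakons with distinct speeds and explicit phases. We also deduce the asymptotic stability of peakon trains under arbitrary small perturbations in the energy space.
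\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study the Novikov equation \cite{No}
\begin{equation}\label{nov}
u_t-u_{txx}+4u^2u_x=3uu_xu_{xx}+u^2u_{xxx},\qquad t\geq0,\ x\in\R .
\end{equation}
It is integrable \cite{HoWa} and conserves $E(u)=\int(u^2+u_x^2)\,dx$. For every $c>0$ it has the peakon and antipeakon solutions $\pm\varphi_c(x-ct)$, where $\varphi_c(x)=\sqrt c\,e^{-|x|}$. We call $m=u-u_{xx}$ the momentum density.

Orbital stability of a peakon was proved by Liu, Liu and Qu \cite{LiLiQu} for $m\ge0$, and without this condition in \cite{ChPe,Pa2}. Asymptotic stability was proved by Palacios \cite{Pa1} and by Chen, Lian, Wang and Xu \cite{CLWX}, following Molinet's work \cite{Mo} on the Camassa--Holm equation. Palacios \cite{Pa2} then treated trains of peakons. His main theorem assumes that $m(0)$ is a finite non-negative measure and that $u(0)$ is $H^1$-close to a well-ordered, well-separated train. It concludes that $u(t)$ approaches a train of peakons with nearby speeds in $H^1((-\infty,z)\cup(\theta t,\infty))$, for small $\theta>0$ and any $z$. All these asymptotic results need both smallness and the sign condition.

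For large data on a zero background, the only results we know concern explicit multipeakons. Hone, Lundmark and Szmigielski \cite{HoLuSz} solved the case of positive amplitudes. Kardell and Lundmark \cite{KaLu} found that with mixed signs several peaks may travel together as an oscillating cluster; see also \cite{LuSz}. For the Camassa--Holm equation, whose spectral problem is self-adjoint, Eckhardt and Teschl \cite{EcTe} proved that data with integrable momentum split into peakons. Here we treat \eqref{nov}, whose spectral problem is not self-adjoint, for all data of finite energy.

\subsection{Initial data space}
Let $\mathcal E=H^1(\R)\cap W^{1,4}(\R)$. Chen, Chen and Liu \cite{ChChLi} proved that each $u_0\in\mathcal E$ generates a unique global conservative weak solution. It is the solution considered throughout. We also use
\[
\mathcal X=\Big\{u\in H^1(\R):\ \sum_{j\in\mathbb Z}\|u_x\|_{L^4(j,j+1)}^2<\infty\Big\}\subset\mathcal E .
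\]
This space contains $H^{5/4}(\R)$. It also contains the space $Y$ of $H^1$ functions whose momentum density is a finite measure. We write $Y_+$ for those with $m\ge0$. Finally, $\mathcal M_n$ is the set of functions $\sum_{i=1}^nm_ie^{-|x-x_i|}$ with $m_i,x_i\in\R$.

To $u\in\mathcal E$ we associate $w=(u+u_x)/\sqrt2$, so that $E(u)=2\|w\|_{L^2}^2$, and the Hilbert--Schmidt operator $A$ on $L^2(\R)$ with kernel
\begin{equation}\label{defA}
A(x,y)=\begin{cases}e^{x-y}w(y)^2,&x<y,\\ 2w(x)w(y)-e^{y-x}w(x)^2,&x>y.\end{cases}
\end{equation}
Here and below $f\otimes g$ is the kernel $f(x)g(y)$. Since $A+A^*=2w\otimes w$, the eigenvalues of $A$ have non-negative real part. For $u=u_0$, let $\Sigma$ be the list of eigenvalues with positive real part, repeated according to algebraic multiplicity. Let $n_\sigma$ be the number of those with real part $\sigma$, and set
\[
\kappa=\tfrac12E(u_0)-\sum_{c\in\Sigma}\re c .
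\]
We shall see that $\kappa\ge0$. With $N(x,y)=\big(e^{(x-y)/2}w(y)-e^{(y-x)/2}w(x)\big)^2\mathbf 1_{y<x}$, we define
\begin{equation}\label{defD}
\phi_\lambda=\sum_{k\ge0}(-\lambda)^kN^ke^{x},\qquad
D(\lambda)=1-\lambda\int e^{-x}w^2\phi_\lambda\,dx=\sum_{k\geq0}(-\lambda)^kd_k .
\end{equation}
The function $D$ is entire, and its zeros are the reciprocals of the non-zero eigenvalues of $A$.

\subsection{Main results}

\begin{thm}[Peakon resolution in the energy space]\label{T1}
Let $u_0\in\mathcal E$. For each $\sigma>0$ with $n_\sigma\ge1$ there are functions $v_\sigma(t)\in\mathcal M_{n_\sigma}$, with all peaks at $\sigma t+o(t)$ and with $E(v_\sigma(t))\to2n_\sigma\sigma$, such that the following holds. For every $\theta>0$ with $n_\theta=0$,
\begin{align}
&\lim_{t\to+\infty}\Big\|u(t)-\sum_{\sigma>\theta}v_\sigma(t)\Big\|_{H^1(\theta t,\infty)}=0,\label{res1}\\
&\lim_{t\to+\infty}\Big\|u(t)-\sum_{\sigma>\theta}v_\sigma(t)\Big\|^2_{H^1(\R)}=2\kappa+2\sum_{\sigma<\theta}n_\sigma\sigma .\label{res2}
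\end{align}
If $n_c=1$, one can take $v_c(t)=\epsilon_c\,\varphi_c(\cdot-ct-x_c)$, where $\epsilon_c=\pm1$ and $x_c\in\R$ are given by
\begin{equation}\label{phase}
\epsilon_c\,e^{x_c}=-\frac{\sqrt{2c}}{D'(1/c)}\Big(\int w\,\phi_{1/c}\,dx\Big)\prod_{c'\in\Sigma,\ \re c'>c}\frac{(c-c')^2}{c\,(c+c')} .
\end{equation}
\end{thm}

Thus $2\kappa$ is the energy that no peakon carries. It is natural to expect that it always vanishes. This is almost true.

\begin{thm}[Radiation]\label{T2}
\emph{(i)} If $u_0\in\mathcal X$, then $\kappa=0$. Hence the right-hand side of \eqref{res2} tends to $0$ with $\theta$, and $\|u(t)\|_{H^1(-\infty,z)}\to0$ for every $z\in\R$.

\emph{(ii)} There is a non-zero $u_0\in\mathcal E$ with $\Sigma=\emptyset$. Its solution satisfies $\|u(t)\|_{H^1(\theta t,\infty)}\to0$ for every $\theta>0$.
\end{thm}

The next corollary removes the smallness hypothesis from the main theorem of \cite{Pa2}. The one after it removes the sign hypothesis.

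\begin{cor}[Non-negative momentum]\label{C1}
Let $u_0\in Y_+\setminus\{0\}$. Then $\Sigma$ consists of simple real eigenvalues $c_1>c_2>\cdots$. Their number equals the number of points in the support of $m(0)$ if this support is finite, and is infinite otherwise. Moreover, for every finite $n\le\#\Sigma$,
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j\le n}\varphi_{c_j}(\cdot-c_jt-x_{c_j})\Big\|_{H^1(\R)}^2=2\sum_{j>n}c_j .
\]
\end{cor}

\begin{cor}[Asymptotic stability of peakon trains]\label{C2}
Let $c_1>\dots>c_n>\theta>0$ and $\delta>0$. There is $\varepsilon>0$ with the following property. Let $v\in\mathcal M_n$ have positive amplitudes and $n$ non-zero eigenvalues, within $\varepsilon$ of $c_1,\dots,c_n$ respectively. If $\|u_0-v\|_{\mathcal E}\le\varepsilon$, then there are $c_j^*\in(c_j-\delta,c_j+\delta)$ and $x_j\in\R$ such that
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^n\varphi_{c_j^*}(\cdot-c_j^*t-x_j)\Big\|_{H^1(\theta t,\infty)}=0 .
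\]
If $u_0\in\mathcal X$, the convergence also holds in $H^1(-\infty,z)$ for every $z$.
\end{cor}

This applies to any fixed positive multipeakon. By Section \ref{s:multi} it also applies, uniformly, to all trains $\sum\varphi_{c_j}(\cdot-z_j)$ with large gaps, in any order. For $u_0\in Y_+$ we have $|u_{0,x}|\le u_0$, so closeness to $v$ in $H^1$ implies closeness in $\mathcal E$.

Along the way we prove the orbital stability of the whole manifold $\mathcal M_n$.

\begin{thm}[Orbital stability of multipeakons with arbitrary signs]\label{T3}
The functional $d_{n+1}\geq0$ vanishes on $\mathcal M_n$ and is Lipschitz on bounded subsets of $\mathcal E$. For every $u_0\in\mathcal E$,
\[
\sup_{t\ge0}\ \dist_{H^1}(u(t),\mathcal M_n)^2\le2(n+1)\,d_{n+1}(u_0)^{1/(n+1)} .
\]
\end{thm}

\begin{rem}
When $n_\sigma\ge2$ we do not describe the motion of the peaks inside the cluster $v_\sigma$. The examples of \cite{KaLu} show that their amplitudes need not converge.
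\end{rem}

\begin{rem}
We do not use the monotonicity and rigidity method of \cite{Mo,Pa1,Pa2}. The operator $A$ extends the matrix of \cite{HoLuSz}, and in Lagrangian variables it evolves by a Toda flow. The factorization \eqref{QR} of such flows goes back to Symes \cite{Sy}. Li \cite{Li1,Li2} used Toda flows of Hilbert--Schmidt operators for the Camassa--Holm equation. As in \cite{EcTe}, the waves are located through the time evolution of the Jost solutions. The number $\kappa$ is the trace defect in Liv\v sic's completeness theorem \cite{GoKr}. The example in Theorem \ref{T2} was suggested by the role of Beurling--Malliavin densities in the type problem for Krein strings.
\end{rem}

\subsection{Organization of this paper}
Section \ref{S2} sets up the Lax equation and the Jost solutions. Theorems \ref{T3}, \ref{T1} and \ref{T2} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}, and the corollaries in Section \ref{S6}. Three technical lemmas are proved in the appendix.

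\section{Preliminaries}\label{S2}

Unless otherwise stated, norms of functions are $L^2$ norms. We write $P_\xi$ for multiplication by $\mathbf 1_{(-\infty,\xi)}$, and $P_\xi^\perp=1-P_\xi$. For the regularized determinant we refer to \cite[Chapter 9]{Si}. We use that $\det_2(1-\lambda A)=\prod(1-\lambda c)e^{\lambda c}$, the product being over the eigenvalues of $A$, and that $\det_2$ is Lipschitz on bounded sets of Hilbert--Schmidt operators.

\subsection{Lagrangian solutions}
A \emph{state} is a triple $(X,p,r)$ of real functions of a label $\xi\in\R$ such that
\[
(X-\xi,p,r)\in W^{1,\infty}\times L^\infty\times(L^2\cap L^\infty),\qquad X_\xi=p^4,\qquad (p,r)\ne(0,0)\ \text{a.e.}
\]
We set $U=\sqrt2\int_{-\infty}^\xi e^{X(\eta)-X(\xi)}p^3r\,d\eta$. A \emph{Lagrangian solution} is a $C^1$ curve of states with
\begin{equation}\label{lag}
X_t=U^2,\qquad p_t=\tfrac1{\sqrt2}Ur-\tfrac12U^2p,\qquad r_t=\tfrac12U^2r-p\int_\xi^\infty e^{X(\xi)-X(\eta)}pr^3\,d\eta .
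\end{equation}

\begin{lem}\label{L:lag}
Every state generates a local Lagrangian solution, which is analytic in $t$. For $u_0\in\mathcal E$ there is a global Lagrangian solution with $p(0)>0$ such that $u(t,X(t,\xi))=U(t,\xi)$, and $r=p\,w(t,X)$ a.e.\ on $\{p\neq0\}$.
\end{lem}

\begin{proof}
See Section \ref{A1}.
\end{proof}

The labels with $p=0$ record the concentration of $u_x^4$ at wave breaking.

\subsection{The Lax equation}
Given a Lagrangian solution, put
\[
a=e^{X/2}p,\quad b=e^{-X/2}r,\quad z=(a,b),\qquad\alpha=a^2,\quad\beta=b^2,\quad\gamma=ab .
\]
Since $e^XU=\sqrt2\int_{-\infty}^\xi a^3b$, the system \eqref{lag} gives
\begin{equation}\label{ab}
a_t=b\int_{-\infty}^\xi a^3b,\qquad b_t=-a\int_\xi^\infty ab^3 .
\end{equation}
On $L^2(d\xi)$ we define the operators
\[
Vf=2\gamma\int_{-\infty}^\xi\gamma f,\qquad Wf=\alpha\int_\xi^\infty\beta f,\qquad J=W^*-W,\qquad A=V-J .
\]
They are $C^1$ in $t$ with values in the Hilbert--Schmidt class. Note that
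\begin{equation}\label{norms}
\|P_\xi\alpha\|^2=\tfrac12e^{2X},\qquad\|W\|_\HS^2=\tfrac12\int r^4,\qquad\|P_\xi^\perp\beta\|^2\le2e^{-2X}\|W\|_\HS^2 .
\end{equation}
We have $A+A^*=2\gamma\otimes\gamma$ and, as kernels,
\[
A=\alpha\otimes\beta-N,\qquad N(\xi,\eta)=\big(z(\xi)\wedge z(\eta)\big)^2\,\mathbf 1_{\eta<\xi}\ \ge0 .
\]
The map $f\mapsto p^2f(X)$ is an isometry from $L^2(dx)$ into $L^2(d\xi)$, and it sends $w$ to $\gamma$. If $p\ne0$ a.e., it is unitary and identifies $A$ and $N$ with the operators of the introduction. For a fixed $u\in\mathcal E$ we may thus take $\xi=x$, $a=e^{x/2}$ and $b=e^{-x/2}w$.

\begin{lem}\label{L:lax}
We have $\alpha_t=V\alpha$, $\beta_t=-V^*\beta$, $\gamma_t=J\gamma$ and $A_t=[J,A]=[V,A]$.
\end{lem}

\begin{proof}
The first three identities follow from \eqref{ab}. For $\xi<\eta$ we have $A(\xi,\eta)=\alpha(\xi)\beta(\eta)$. Since $V$ is lower triangular, for such $\xi,\eta$
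\[
[V,A](\xi,\eta)=(V\alpha)(\xi)\beta(\eta)-\alpha(\xi)(V^*\beta)(\eta)=A_t(\xi,\eta).
\]
Also $[V,A]=[J,A]$, because $V=J+A$. Since $J$ is skew and $\gamma_t=J\gamma$, we have $(A+A^*)_t=[J,A+A^*]$. So $A_t-[J,A]$ is skew and its kernel vanishes above the diagonal. Hence it is zero.
\end{proof}

Write $A_0=A(0)$ and $\gamma_0=\gamma(0)$. Let $\Omega_t=J\Omega$ and $\Phi_t=V\Phi$, with $\Omega(0)=\Phi(0)=1$. Then $\Omega$ is orthogonal and
\begin{equation}\label{QR}
A(t)=\Omega A_0\Omega^*,\qquad\gamma(t)=\Omega\gamma_0,\qquad\Omega=\Phi\,e^{-tA_0}=(\Phi^*)^{-1}e^{tA_0^*} .
\end{equation}
Indeed, $\Omega e^{tA_0}$ solves the equation for $\Phi$. Moreover, $\Phi$ is lower triangular and $(\Phi^*)^{-1}$ is upper triangular:
\begin{equation}\label{tri}
P_\xi\Phi=P_\xi\Phi P_\xi,\qquad P_\xi^\perp(\Phi^*)^{-1}=P_\xi^\perp(\Phi^*)^{-1}P_\xi^\perp .
\end{equation}
In particular, $\|\gamma\|$ is conserved and $\|W\|_\HS\le\|A\|_\HS=\|A_0\|_\HS$ for all $t$.

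\subsection{Jost solutions}
Define
\[
\phi_\lambda=\sum_{k\ge0}(-\lambda)^kN^k\alpha,\qquad\psi_\lambda=\sum_{k\ge0}(-\lambda)^kh_k,\qquad h_k=(N^*)^k\beta .
\]
For an interval $I$ of labels, let $D_I(\lambda)=\sum_k(-\lambda)^kd_k(I)$, where $d_0=1$ and
\begin{equation}\label{dk}
d_k(I)=\int_{\xi_1<\dots<\xi_k,\ \xi_i\in I}a(\xi_1)^2\prod_{i=1}^{k-1}\big(z(\xi_i)\wedge z(\xi_{i+1})\big)^2\,b(\xi_k)^2\,d\xi_1\cdots d\xi_k .
\end{equation}
Thus $D:=D_\R=1-\lambda\int\beta\phi_\lambda=1-\lambda\int\alpha\psi_\lambda$, in agreement with \eqref{defD}.

\begin{lem}\label{L:jost}
These series converge for all $\lambda\in\mathbb C$. For $\lambda$ in a bounded set,
\begin{equation}\label{jb}
\|P_\xi\phi_\lambda(t)\|\le Ce^{X(t,\xi)},\qquad\|P_\xi^\perp\psi_\lambda(t)\|\le Ce^{-X(t,\xi)},
\end{equation}
with $C$ independent of $t$ and $\xi$. Moreover $\partial_t\phi_\lambda=V\phi_\lambda$ and $\partial_t\psi_\lambda=-V^*\psi_\lambda$.
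\end{lem}

\begin{proof}
See Section \ref{A2}.
\end{proof}

\begin{lem}\label{L:res}
For every interval $I$ and every $\xi$,
\begin{gather}
D_I(\lambda)=e^{-\lambda\|\mathbf 1_I\gamma\|^2}\det\nolimits_2(1-\lambda\mathbf 1_IA\mathbf 1_I),\label{det}\\
(1-\lambda P_\xi AP_\xi)P_\xi\phi_\lambda=D_{(-\infty,\xi)}(\lambda)\,P_\xi\alpha .\label{cut}
\end{gather}
In particular, $D$ is conserved. Let $\Gamma$ be a cycle avoiding $0$ and the spectrum of $A$, let $f$ be entire, and set $f_\Gamma(A)=\frac1{2\pi i}\oint_\Gamma f(c)(c-A)^{-1}dc$. If $\xi\le\eta$, or if $\Gamma$ does not wind around $0$, then
\begin{equation}\label{corner}
P_\xi f_\Gamma(A)P_\eta^\perp=\frac1{2\pi i}\oint_\Gamma f(c)\,\frac{P_\xi\phi_{1/c}\otimes P_\eta^\perp\psi_{1/c}}{c^2D(1/c)}\,dc .
\end{equation}
\end{lem}

\begin{proof}
Identity \eqref{cut} follows from $\phi_\lambda+\lambda N\phi_\lambda=\alpha$. For the other two, first restrict $z$ to a bounded interval. Then $N$ is a Volterra operator with bounded kernel, and $A=\alpha\otimes\beta-N$ with $\int\alpha\beta=\|\gamma\|^2$. The formulas for rank-one perturbations give \eqref{det} and
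\[
(c-A)^{-1}=(c+N)^{-1}+\frac{\phi_{1/c}\otimes\psi_{1/c}}{c^2D(1/c)} .
\]
The first term is lower triangular and holomorphic for $c\ne0$, so it does not contribute to \eqref{corner}. Now let the interval increase. The operators converge in Hilbert--Schmidt norm, and the series converge by dominated convergence, since $N\geq0$.
\end{proof}

Let $c\neq0$ be an eigenvalue of algebraic multiplicity $k$, so that $D$ vanishes to order $k$ at $1/c$. Apply \eqref{corner} with $f=1$ and a small circle around $c$, and count dimensions. We find that
\begin{equation}\label{span}
\partial_\lambda^j\phi_\lambda|_{\lambda=1/c}\quad\text{and}\quad\partial_\lambda^j\psi_\lambda|_{\lambda=1/c},\qquad0\le j<k,
\end{equation}
are bases of the generalized eigenspaces of $A$ and $A^*$ respectively. Since $D(1/c)=0$, the functions $\phi_{1/c}$ and $\psi_{1/c}$ are eigenvectors.

\subsection{Multipeakons}\label{s:multi}
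Let $u=\sum m_ie^{-|x-x_i|}$ with $x_1<\dots<x_n$. Then $w=\sum m_ik_i$, where $k_i=\sqrt2e^{x-x_i}\mathbf 1_{x<x_i}$. Hence $u\in\mathcal M_n$ exactly when $e^{-x}w$ is a step function with at most $n$ jumps that vanishes near $+\infty$. We call such a function an \emph{$n$-step function}. Moreover,
\[
\langle k_i,k_j\rangle=e^{-|x_i-x_j|},\qquad A=\sum_{i,j}\big(1+\sgn(i-j)\big)m_im_j\,k_i\otimes k_j .
\]
For the second formula, note that both sides have the same kernel above the diagonal and the same symmetric part. So the non-zero eigenvalues of $A$ are those of the matrix
\[
\big(1+\sgn(i-j)\big)_{i,j}\ \mathrm{diag}(m_i)\ \big(e^{-|x_i-x_j|}\big)_{i,j}\ \mathrm{diag}(m_i).
\]
They tend to the numbers $m_i^2$ as the gaps tend to infinity. If all $m_i>0$, they are positive and simple \cite{HoLuSz}.

\section{Orbital stability of multipeakons in the energy space}\label{S3}

\subsection{General estimates}
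Put $\rho=e^{-x}w$ and $s=e^{2x}/2$, so that $w^2dx=\rho^2ds$. For an interval $K$ of the $x$-axis let
\[
\tilde d_k(K)=\int_{x_1<\dots<x_k,\ x_i\in K}\ \prod_{i=1}^{k-1}\big(\rho(x_i)-\rho(x_{i+1})\big)^2\,\rho(x_k)^2\,ds_1\cdots ds_k .
\]
If $K=X(I)$, this is the part of \eqref{dk} where $p(\xi_i)\neq0$ for all $i$. Hence $\tilde d_k(K)\le d_k(I)$, with equality if $p\ne0$ a.e.

\begin{lem}\label{L:greedy}
Let $K=(x_-,x_+)$ with $-\infty\le x_-<x_+<\infty$, and let $\varepsilon>\tilde d_{n+1}(K)^{1/(n+1)}$. Then there is an $n$-step function $\rho_*$ with $\|w-e^x\rho_*\|_{L^2(K)}^2\le(n+1)\varepsilon$.
\end{lem}

\begin{proof}
Starting from $x_-$, choose consecutive intervals $K_1,\dots,K_n$ such that
\[
\min_{\tau\in\R}\int_{K_i}(\rho-\tau)^2ds=\varepsilon,
\]
and let $\rho_*$ be the minimizing constant on $K_i$. The left-hand side is continuous in the right endpoint of $K_i$. If $x_+$ is reached first, we stop there, set $\rho_*=0$ beyond $x_+$, and are done.

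Otherwise let $K_{n+1}$ be the rest of $K$, and set $\rho_*=0$ to the right of $K_n$. Restrict the integral $\tilde d_{n+1}(K)$ to $K_1\times\dots\times K_{n+1}$, and integrate in $s_1,\dots,s_n$ in this order. This gives $\tilde d_{n+1}(K)\ge\varepsilon^n\int_{K_{n+1}}\rho^2ds$. So the error on $K_{n+1}$ is also at most $\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Apply Lemma \ref{L:greedy} to $w(t)$ on $(-\infty,x_+)$, with $x_+\to\infty$. Since $\tilde d_{n+1}(\R)\le d_{n+1}(\R)=d_{n+1}(u_0)$, we get the stated inequality. If $\rho$ is an $n$-step function, the integrand of $\tilde d_{n+1}$ vanishes. Finally, $u\mapsto A$ is Lipschitz from bounded sets of $\mathcal E$ to the Hilbert--Schmidt class. By \eqref{det}, so is $u\mapsto D$, locally uniformly in $\lambda$, and hence so is $d_{n+1}$. \qed

\section{Peakon resolution}\label{S4}

\subsection{Localization of the spectrum}
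Let $\theta>0$ with $n_\theta=0$. Let $\Pi$ be the Riesz projection of $A_0$ for the finitely many eigenvalues with real part greater than $\theta$. Put $\F=\ran\Pi$ and $\F^*=\ran\Pi^*$, and let $Q_\theta$ be the orthogonal projection onto $\F$. For any orthogonal projection $Q$ of finite rank,
\begin{equation}\label{trace}
\operatorname{tr}(QA_0Q)=\|Q\gamma_0\|^2 .
\end{equation}
Hence $\|Q_\theta\gamma_0\|^2=\sum_{\sigma>\theta}n_\sigma\sigma$, which proves $\kappa\ge0$.

If $A_0f=0$ or $A_0^*f=0$, then $f\perp\gamma_0$. So $\ker A_0=\ker A_0^*$, and the space $\mathcal H=\overline{\ran A_0^*}$ reduces $A_0$ and contains $\gamma_0$ and $\F$.

The first lemma deals with data that end on the right with finitely many peaks. All its objects are taken at $t=0$.

\begin{lem}\label{L:steps}
Suppose that $h_k=0$ a.e.\ on $(\eta,\infty)$ for some $k$. Then $P_\eta^\perp\mathcal H\subset\operatorname{span}\{P_\eta^\perp h_j:\ j<k\}$.
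\end{lem}

\begin{proof}
See Section \ref{A3}.
\end{proof}

The next lemma is the core of the proof. Let $\xi_\theta(t)$ be any label with $X(t,\xi_\theta(t))=\theta t$.

\begin{lem}\label{L:loc}
For every $g\in\mathcal H$ we have $\Omega(t)^*P_{\xi_\theta(t)}^\perp\Omega(t)g\to Q_\theta g$ in $L^2$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Choose $0<\theta'<\theta<\theta''$ so that no eigenvalue has real part in $[\theta',\theta'']$. Let $\Gamma_+\subset\{\re c>\theta''\}$ and $\Gamma_-\subset\{\re c<\theta'\}$ enclose the two parts of the spectrum. Write $P=P_{\xi_\theta(t)}$ and $n=\dim\F$. By Lemma \ref{L:jost} and \eqref{tri},
\begin{equation}\label{evo}
P_\xi\Phi P_\xi\phi_\lambda(0)=P_\xi\phi_\lambda(t),\qquad P_\xi^\perp(\Phi^*)^{-1}P_\xi^\perp\psi_\lambda(0)=P_\xi^\perp\psi_\lambda(t).
\end{equation}
The first identity also holds with $\alpha=\phi_0$ in place of $\phi_\lambda$.

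\medskip
\textbf{Step 1: Fast vectors lie to the right.} By \eqref{QR}, \eqref{tri}, \eqref{corner} and \eqref{evo},
\[
P\Omega\Pi P_\eta^\perp=\frac1{2\pi i}\oint_{\Gamma_+}e^{-tc}\,\frac{P\phi_{1/c}(t)\otimes P_\eta^\perp\psi_{1/c}(0)}{c^2D(1/c)}\,dc .
\]
By \eqref{jb}, this operator has norm at most $C_\eta e^{(\theta-\theta'')t}$. For very negative $\eta$, the range of $\Pi P_\eta^\perp$ is $\F$. So $P\Omega f\to0$ for all $f\in\F$.

Since $\ran(1-\Pi^*)=\F^\perp$, it remains to prove that
\begin{equation}\label{goal}
P^\perp\Omega(1-\Pi^*)g\to0
\end{equation}
for all $g\in\mathcal H$. The vectors $g\in L^2$ that satisfy \eqref{goal} form a closed subspace, which contains $\F^*$.

\medskip
\textbf{Step 2: Slow labels.} Let $\eta_*\in(-\infty,+\infty]$ be the supremum of the labels $\eta$ for which $P_\eta^\perp$ is injective on $\F^*$. Fix $\eta<\eta_*$. By duality, $\Pi P_\eta^\perp$ maps onto $\F$. So there is $f\in L^2$ with $P_\eta f=P_\eta\alpha(0)$ and $\Pi f=0$. Then
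\[
\tfrac1{\sqrt2}e^{X(t,\eta)}=\|P_\eta\alpha(t)\|=\|P_\eta\Phi f\|\le\|e^{tA_0}f\|\le Ce^{\theta't} .
\]
Hence $\xi_\theta(t)>\eta$ for large $t$. For such $t$ we use the last formula in \eqref{QR} and the transpose of \eqref{corner}. We obtain
\[
P^\perp\Omega(1-\Pi^*)P_\eta=\frac1{2\pi i}\oint_{\Gamma_-}e^{tc}\,\frac{P^\perp\psi_{1/c}(t)\otimes P_\eta\phi_{1/c}(0)}{c^2D(1/c)}\,dc .
\]
By \eqref{jb}, the norm of this operator is at most $C_\eta e^{(\theta'-\theta)t}$. Letting $\eta\uparrow\eta_*$, we see that \eqref{goal} holds for every $g\in L^2$ supported in $(-\infty,\eta_*]$. If $\eta_*=+\infty$, we are done.

\medskip
\textbf{Step 3: The remaining labels.} Assume $\eta_*<\infty$, so that $n\ge1$. Let $\varpi(\tau)=\prod(1+\tau/c)$, the product being over the $n$ eigenvalues enclosed by $\Gamma_+$. By \eqref{span}, $\F^*$ consists of the functions $\sum_k\omega_kh_k$ with
\[
\sum_k\omega_k\tau^k=q(\tau)/\varpi(\tau),\qquad\deg q<n .
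\]
In particular, $\omega_0,\dots,\omega_{n-1}$ can be prescribed arbitrarily.

Let $\eta>\eta_*$. Then one of these functions, with $q\ne0$, vanishes on $(\eta,\infty)$. Applying the upper triangular operator $\varpi(N^*)$, we get $q(N^*)\beta=0$ on $(\eta,\infty)$. So the functions $P_\eta^\perp h_k$ satisfy a linear recurrence of order $\deg q$. Their generating function is therefore rational, with numerator of degree less than $\deg q$. It is also entire, by Lemma \ref{L:jost}. Hence it is a polynomial of degree less than $n-1$.

It follows that $h_k=0$ on $(\eta_*,\infty)$ for all $k\ge n-1$. Therefore $P_{\eta_*}^\perp\F^*$ is the span of all the $P_{\eta_*}^\perp h_k$. By Lemma \ref{L:steps}, it contains $P_{\eta_*}^\perp\mathcal H$. So each $g\in\mathcal H$ is the sum of an element of $\F^*$ and an $L^2$ function supported in $(-\infty,\eta_*]$. Both satisfy \eqref{goal}.
\end{proof}

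\subsection{End of the proof of Theorem \ref{T1}}
Fix $\sigma$ with $n=n_\sigma\ge1$. Choose $0<\theta_1<\sigma<\theta_2$ so that $\sigma$ is the only real part of an eigenvalue in $[\theta_1,\theta_2]$. Write
\[
Q_i=Q_{\theta_i},\quad Q=Q_1-Q_2,\qquad I_-=(-\infty,\xi_{\theta_1}(t)),\quad I=(\xi_{\theta_1}(t),\xi_{\theta_2}(t)).
\]
The projection $Q$ does not depend on the choice of $\theta_1,\theta_2$.

\medskip
\textbf{Step 1: Convergence of the determinants.} By Lemma \ref{L:loc}, we have $\Omega^*\mathbf 1_I\Omega\to Q$ and $\Omega^*\mathbf 1_{I_-}\Omega\to1-Q_1$ strongly on $\mathcal H$. Recall that $A_0$ is Hilbert--Schmidt and vanishes on $\mathcal H^\perp$, and that $\mathcal H$ reduces it. Hence
\begin{equation}\label{conv}
\Omega^*\mathbf 1_I\gamma\to Q\gamma_0,\qquad\Omega^*\mathbf 1_IA\mathbf 1_I\Omega\to QA_0Q,\qquad\mathbf 1_{I_-}A\mathbf 1_I\to0,
\end{equation}
the last two limits in Hilbert--Schmidt norm. For the third we used $(1-Q_1)A_0Q=0$. The first two limits also hold with $I_-$ and $1-Q_1$ in place of $I$ and $Q$. The operator $A_0$ is block triangular with respect to $Q_2$, $Q$ and $1-Q_1$. So \eqref{det} and \eqref{trace} give, locally uniformly in $\lambda$,
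\begin{equation}\label{convD}
D_I(\lambda)\to\prod_{\re c=\sigma}(1-\lambda c),\qquad D_{I_-}(\lambda)\to D_-(\lambda):=D(\lambda)\prod_{\re c\ge\sigma}(1-\lambda c)^{-1} .
\end{equation}

\medskip
\textbf{Step 2: Construction of $v_\sigma$.} Let $K=(\theta_1t,\theta_2t)$. The first limit in \eqref{convD} has degree $n$, so $d_{n+1}(I)\to0$. By Lemma \ref{L:greedy} there are $n$-step functions $\rho_*(t)$ with $\|w-e^x\rho_*\|_{L^2(K)}\to0$.

The first limit in \eqref{conv} does not depend on $\theta_1,\theta_2$. By a diagonal argument there is $\delta(t)\to0$ such that $\|w\|_{L^2(K\setminus K')}\to0$, where $K'=\{|x-\sigma t|\le\delta(t)t\}$. We now modify $\rho_*$ without increasing its number of jumps. To the right of $K'$ we set $\rho_*=0$. Among the $n+1$ unit intervals just to the left of $K'$, one has no jump in its interior. The norm of $e^x\rho_*$ on this interval tends to zero. We extend the value of $\rho_*$ on it to $-\infty$. After these changes,
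\[
\|\mathbf 1_Kw-e^x\rho_*\|_{L^2(\R)}\to0,
\]
and all jumps lie at $\sigma t+o(t)$. Let $v_\sigma(t)\in\mathcal M_n$ be the function associated with $e^x\rho_*$. Then $E(v_\sigma)\to2\|Q\gamma_0\|^2=2n\sigma$.

Now let $\theta>0$ with $n_\theta=0$, and put $f=u-\sum_{\sigma>\theta}v_\sigma$. By Lemma \ref{L:loc},
\[
\tfrac1{\sqrt2}(f+f_x)-\mathbf 1_{x<\theta t}\,w\to0\ \text{ in }L^2(\R),\qquad\|\mathbf 1_{x<\theta t}\,w\|^2\to\|(1-Q_\theta)\gamma_0\|^2 .
\]
This proves \eqref{res2}. The same limits hold with $\theta$ replaced by a slightly smaller number. Hence $f(\theta t)=\int_{-\infty}^{\theta t}e^{x-\theta t}(f+f_x)\,dx\to0$. Since $\|f\|_{H^1(\theta t,\infty)}^2=\int_{\theta t}^\infty(f+f_x)^2dx+f(\theta t)^2$, we get \eqref{res1}.

\medskip
\textbf{Step 3: The phase.} Assume $n=1$. The eigenvalue is then real, $c=\sigma$, and we put $\lambda=1/c$. By Step 2, $v_c=\epsilon(t)\varphi_c(\cdot-x(t))+o(1)$ in $H^1$, with $\epsilon(t)=\pm1$ and $x(t)=ct+o(t)$. Also $\|Q\gamma_0\|^2=c$ and $QA_0Q=Q\gamma_0\otimes Q\gamma_0$.

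Write the eigenvector $f=\phi_\lambda(0)$ as $f=Q_2f+kQ\gamma_0$, with $k\neq0$. Since $Q_2A_0^*Q=0$, we have $Q_2A_0Q\gamma_0=2cQ_2\gamma_0$. With $A_2=A_0|_{\ran Q_2}$, the equation $A_0f=cf$ thus gives $(c-A_2)Q_2f=2ckQ_2\gamma_0$. Therefore
\begin{equation}\label{kk}
\langle\gamma_0,f\rangle=ck\big(1+2\langle(c-A_2)^{-1}Q_2\gamma_0,Q_2\gamma_0\rangle\big)=ck\,\frac{\det(c+A_2^*)}{\det(c-A_2)}=ck\prod_{\re c'>c}\frac{c+c'}{c-c'} .
\end{equation}

Let $\xi$ be a label with $X(t,\xi)=x(t)-1$, and let $g=P_\xi\mathbf 1_I\gamma(t)$. Then, in $L^2$,
\begin{equation}\label{gg}
g=\epsilon(t)\sqrt{2c}\,e^{-x(t)}P_\xi\alpha+o(1),\qquad\|g\|^2\to ce^{-2} .
\end{equation}
By \eqref{evo}, \eqref{QR} and Lemma \ref{L:loc},
\[
e^{-ct}P_\xi\phi_\lambda(t)=P_\xi\Omega f=kg+o(1).
\]
By \eqref{conv}, up to $o(1)$ in Hilbert--Schmidt norm, $P_\xi AP_\xi$ is block triangular with diagonal blocks $\mathbf 1_{I_-}A\mathbf 1_{I_-}$ and $g\otimes g$. More precisely,
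\[
P_\xi AP_\xi g=ce^{-2}g+o(1),\qquad D_{(-\infty,\xi)}(\lambda)\to(1-e^{-2})D_-(\lambda)\ne0 .
\]
Inserting this in \eqref{cut}, we get $kg+o(1)=(D_-(\lambda)+o(1))\,e^{-ct}P_\xi\alpha$. Comparison with \eqref{gg} gives
\[
\epsilon(t)\,e^{x(t)-ct}\to\frac{\sqrt{2c}\,k}{D_-(1/c)},\qquad\text{where}\quad D_-(1/c)=-\frac{D'(1/c)}c\prod_{\re c'>c}\frac c{c-c'} .
\]
Together with \eqref{kk}, this is \eqref{phase}. \qed

\section{Radiation}\label{S5}

\subsection{Proof of Theorem \ref{T2} (i)}
We work at $t=0$, with $\xi=x$. By \eqref{det}, for $\lambda>0$,
\begin{equation}\label{low}
D(-\lambda)=e^{\kappa\lambda}\prod|1+\lambda c|\ \ge\ e^{\kappa\lambda},
\end{equation}
where the product runs over all eigenvalues. Let $\rho_*$ be a step function with finitely many jumps that vanishes near $+\infty$. Put $\tilde w=w-e^x\rho_*$ and $\tilde b=e^{-x/2}\tilde w$.

We use the functions $\bar R$ and $y$ of Section \ref{A2}, with bounds that do not depend on the truncation made there. By \eqref{ric} we have $0\le y\le\lambda e^{2x}$. So the jumps of $\rho_*$ contribute $O(\log\lambda)$ to $\log\bar R$ as $\lambda\to\infty$. Integrating the equation for $y$ over $(j,j+1)$ gives
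\[
2\lambda\int_j^{j+1}\tilde b^4y^2\le y(j)+2\lambda\int_j^{j+1}e^{2x}\,dx\le\lambda e^{2j+2} .
\]
By the Cauchy--Schwarz inequality, $\int_j^{j+1}\tilde b^4y\le2\|\tilde w\|_{L^4(j,j+1)}^2$. Also $\int_j^{j+1}a^2\tilde b^2\le\|\tilde w\|_{L^4(j,j+1)}^2$. Hence \eqref{ric} yields
\[
\log D(-\lambda)\le6\lambda\sum_j\|\tilde w\|^2_{L^4(j,j+1)}+O(\log\lambda).
\]
If $u_0\in\mathcal X$, we can choose $\rho_*$ so that the sum is arbitrarily small. By \eqref{low}, $\kappa=0$. Finally, each $v_\sigma(t)$ tends to zero in $H^1(-\infty,z)$, so the last assertion follows from \eqref{res2} on letting $\theta\to0$. \qed

\subsection{Proof of Theorem \ref{T2} (ii)}
We use two results of Krein on strings; see \cite{KaKr,KoWa}.

\smallskip
(K1) Let $H(\zeta)=\sum_j\mu_j/(\tau_j+\zeta)$, with $\mu_j,\tau_j>0$, $\sum1/\tau_j<\infty$ and $\ell=H(0)<\infty$. Then there is a string on $[0,\ell)$, with non-decreasing mass function $M$, whose spectrum is $\{\tau_j\}$ and whose Weyl function is $H$. It satisfies $\int(\ell-y)\,dM=\sum1/\tau_j$, and $H(\zeta)=-\chi(0)/\chi'(0-)$, where
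\[
\chi(y)=\ell-y+\zeta\int_y^\ell(y'-y)\chi(y')\,dM(y').
\]

(K2) For $y_0<\ell$, the string restricted to $[0,y_0]$, with a Dirichlet condition at $y_0$, has $\frac\omega\pi\int_0^{y_0}\sqrt{M'}\,dy+o(\omega)$ eigenvalues below $\omega^2$.

\smallskip
For $\zeta=\lambda^2$ put $G=\lambda\chi(0)$ and $F=-\chi'(0-)$, so that $G/F=\lambda H$. Iterating the equation for $\chi$ expresses $G$ and $F$ as sums of integrals over increasing sequences of points. The points carry the measures $\lambda\,dy$ and $\lambda\,dM$ alternately, and the last one carries $\lambda\,dy$. The odd function $G$ collects the sequences that start with $dy$. The even function $F$ collects those that start with $dM$, and the empty sequence.

\medskip
\textbf{Step 1: Two singular strings.} Let $\Lambda$ be the set of integers in $\bigcup_{k\ge0}[4^k,2\cdot4^k)$, and put
\[
Z_+(\lambda)=\sum_{j\in\Lambda}\frac{2\lambda}{\lambda^2+\pi^2j^2},\qquad Z_-(\lambda)=\frac1\lambda+\sum_{j\geq1,\,j\notin\Lambda}\frac{2\lambda}{\lambda^2+\pi^2j^2} .
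\]
Then $Z_++Z_-=\coth\lambda$. The functions $H_+(\lambda^2)=Z_+/\lambda$ and $H_-(\lambda^2)=1/(\lambda Z_-)$ are as in (K1). Indeed, $H_-$ is the reciprocal of an unbounded complete Bernstein function, and its poles interlace the points $-\pi^2j^2$, $j\notin\Lambda$. We obtain two strings $(\ell_\pm,M_\pm)$, with $\ell_-=1$.

For each string there are arbitrarily large $\omega$ such that $(\omega^2,4\omega^2)$ contains at most one eigenvalue. A Dirichlet condition at $y_0$ is a rank-one perturbation of the Green operator. So the restricted string has at most two eigenvalues in these intervals. By (K2), $M_\pm'=0$ a.e.

\medskip
\textbf{Step 2: A state with $\Sigma=\emptyset$.} Let $\mu$ be the measure on $\{s>0\}$ that is the sum of the image of $dM_-$ under $y\mapsto1-y$ and the image of $dy|_{(0,\ell_+)}$ under $y\mapsto1+M_+(y)$. It is singular by Step 1, and $\int s\,d\mu<\infty$ by (K1). Let $\nu$ be the finite singular measure $2s\,d\mu$, written in the variable $x$, where $s=e^{2x}/2$.

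Let $X$ be the generalized inverse of $x\mapsto x+\nu((-\infty,x))$. Then $X_\xi\in\{0,1\}$ a.e., and $X$ maps $X_\xi\,d\xi$ to $dx$ and $(1-X_\xi)\,d\xi$ to $\nu$. With $w=e^x\mathbf 1_{s<1}$, we define a state by
\[
p=X_\xi,\qquad r=p\,w(X)+1-p .
\]
It has $\|\gamma\|=1$ and $U>0$. Its labels are of three types:
\begin{itemize}
\item type $L$, where $p=1$ and $s<1$: here $z=a\,(1,1)$, and $a^4d\xi$ corresponds to $ds$;
\item type $R$, where $p=1$ and $s>1$: here $z=a\,(1,0)$, and $a^4d\xi$ corresponds to $ds$;
\item type $S$, where $p=0$: here $z=b\,(0,1)$, and $b^4d\xi$ corresponds to $d\mu$.
\end{itemize}
Any two of these three directions have wedge product $\pm1$. By \eqref{dk}, $D(-\lambda)$ is the sum of the integrals over all increasing sequences of labels in which consecutive types differ, the first type is not $S$, and the last is not $R$. Each point carries $\lambda\,ds$ or $\lambda\,d\mu$.

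Cut such a sequence at the junction $s=1$ of the two strings, and read both halves outward. On the left, $L$ corresponds to $dy$ and $S$ to $dM_-$. On the right, $S$ corresponds to $dy$ and $R$ to $dM_+$. The pairs of types allowed at the junction are $(L,S)$, $(S,R)$ and $(L,R)$, where an empty left half counts as $S$ and an empty right half as $R$. Hence
\[
D(-\lambda)=G_-G_++F_-F_++G_-F_+=G_-F_+\,(Z_++Z_-+1)=G_-F_+\,(1+\coth\lambda).
\]
As $G_-F_+$ is odd, $D(\lambda)=e^{-2\lambda}D(-\lambda)$. So the non-zero spectrum of $A$ is symmetric under $c\mapsto-c$. It lies in $\{\re c\ge0\}$, so it is purely imaginary.

\medskip
\textbf{Step 3: Removing the concentration.} Let this state evolve by Lemma \ref{L:lag}. For a.e.\ $\xi$, the function $t\mapsto p(t,\xi)$ is analytic near $t=0$. It is not identically zero, because $p_t=Ur/\sqrt2>0$ at $t=0$ wherever $p=0$. By Fubini's theorem there is a time $t_0$ with $p(t_0,\cdot)\ne0$ a.e.

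Define $u_0$ by $u_0(X(t_0,\xi))=U(t_0,\xi)$. Its function $w$ satisfies $\int w^2dx=\|\gamma\|^2=1$ and $\int w^4dx=\int r^4d\xi<\infty$. So $u_0\in\mathcal E\setminus\{0\}$. Its operator \eqref{defA} is unitarily equivalent to $A(t_0)$, and hence to $A_0$. Thus $\Sigma=\emptyset$, and \eqref{res1} concludes the proof. \qed

\section{Asymptotic stability of a train of peakons}\label{S6}

\subsection{Proof of Corollary \ref{C1}}
For $u_0\in Y_+$ there is a global solution with values in $Y_+$, and it is a limit of smooth solutions; see \cite{WuYi} and \cite[Section 2]{Pa2}. By the continuous dependence proved in \cite{ChChLi}, it is the conservative solution. It satisfies $|u_x|\le u$, so the flow of $u^2$ is bi-Lipschitz and $p\ne0$ a.e. At each time, $\rho(x)=2^{-1/2}\int_x^\infty e^{-y}\,dm(y)$ is non-negative and non-increasing.

\medskip
\textbf{Step 1: The eigenvalues are positive.} Any non-negative, non-increasing $\rho$ with $e^x\rho\in L^2\cap L^4$ can be approximated in this norm by non-increasing step functions that vanish near $+\infty$. These correspond to positive multipeakons. By Section \ref{s:multi} and Hurwitz's theorem, all zeros of $D$ are positive.

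\medskip
\textbf{Step 2: They are simple.} Suppose that $\lambda=1/c$ is a multiple zero of $D$. Fix $t$ and $\xi$, and multiply the measure $ds$ by $1+\varepsilon$ to the left of $X(t,\xi)$. After a change of the variable $s$, this gives another non-increasing $\rho$. So its function $D^\varepsilon$ has only real zeros, for small $\varepsilon$ of either sign. By \eqref{dk},
\[
\partial_\varepsilon D^\varepsilon(\lambda)\big|_{\varepsilon=0}=-\lambda\int_{-\infty}^\xi\phi_\lambda\psi_\lambda .
\]
If this were non-zero, the multiple zero would produce non-real zeros for one sign of $\varepsilon$. So the integral vanishes for all $t$ and $\xi$. Differentiating it in $t$ with Lemma \ref{L:jost}, we find
\[
\Big(\int_{-\infty}^\xi\gamma\phi_\lambda\Big)\Big(\int_\xi^\infty\gamma\psi_\lambda\Big)=0\qquad\text{for all }\xi .
\]
As $\xi\to-\infty$, the second factor tends to $\langle\gamma,\psi_\lambda\rangle$, whose square is $c\|\psi_\lambda\|^2\ne0$. So $\gamma\phi_\lambda=0$ near $-\infty$. There $\gamma\neq0$ a.e., hence $\phi_\lambda=0$ near $-\infty$. This contradicts $\phi_\lambda+\lambda N\phi_\lambda=\alpha$.

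\medskip
\textbf{Step 3: Conclusion.} By Theorem \ref{T2}, $\kappa=0$, so $D(\lambda)=\prod_j(1-\lambda c_j)$. By the formula for $\tilde d_k$, we have $d_k>0$ exactly when the support of $m(0)$ has at least $k$ points. This gives the number of eigenvalues. Since $u\ge0$, all signs $\epsilon_{c_j}$ are positive. The limit is then \eqref{res2}. \qed

\subsection{Proof of Corollary \ref{C2}}
We have $|v_x|\le v$, and $E(v)$ is twice the sum of the eigenvalues of $v$. So $v$ lies in a bounded subset of $\mathcal E$ that depends only on the $c_j$. Let $u^\tau=v+\tau(u_0-v)$ for $\tau\in[0,1]$. The function $D$ of $u^\tau$ is $O(\varepsilon)$-close to $\prod(1-\lambda c_j)$ on the disc $|\lambda|\le2/\theta$. By Rouch\'e's theorem, for small $\varepsilon$ the eigenvalues of $u^\tau$ with $|c|\geq\theta/2$ are $n$ simple ones, close to $c_1,\dots,c_n$. They are real, because $D$ is real. By Theorems \ref{T1} and \ref{T2}, it only remains to check that the signs in \eqref{phase} are positive.

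They are positive for $\tau=0$, by Corollary \ref{C1}. Each of these eigenvalues $c$ depends continuously on $\tau$, and so do its eigenline and $D'(1/c)\neq0$. The eigenvector $\phi_{1/c}$ is normalized by \eqref{cut}. For very negative $\xi$ the operator in \eqref{cut} is invertible for all $\tau$, so $\phi_{1/c}$ is continuous in $\tau$ as well. Finally, $\langle w,\phi_{1/c}\rangle^2=c\|\phi_{1/c}\|^2\ne0$. So the right-hand side of \eqref{phase} is continuous in $\tau$ and never vanishes. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{L:lag}}\label{A1}
By Young's inequality and the identity $U_\xi=\sqrt2p^3r-UX_\xi$, the right-hand side of \eqref{lag} is an analytic map of $W^{1,\infty}\times L^\infty\times(L^2\cap L^\infty)$ into itself. This gives a local analytic solution. The constraints persist, because $(X_\xi-p^4)_t=-2U^2(X_\xi-p^4)$ and because $(p,r)$ solves a linear system for each $\xi$.

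Now let $u_0\in\mathcal E$. In \cite[Sections 3--4]{ChChLi} the conservative solution is given by $u(t,X)=U$, where $(U,v,\zeta)\in\mathcal E\times(L^2\cap L^\infty)\times L^\infty$ is a global solution of
\begin{gather*}
U_t=-\partial_xP_1-P_2,\qquad v_t=-U\sin^2\tfrac v2+2B\cos^2\tfrac v2,\qquad\zeta_t=\zeta\,(2B+U)\sin v,\\
X_t=U^2,\qquad X_\xi=\zeta\cos^4\tfrac v2,\qquad U_\xi=\zeta\sin\tfrac v2\cos^3\tfrac v2 .
\end{gather*}
Here $B=U^3-P_1-\partial_xP_2$, while $P_1$ and $P_2$ are the convolutions of $\frac12e^{-|x|}$ with $\frac32uu_x^2+u^3$ and $\frac12u_x^3$, written as integrals over labels. The function $\zeta$ is bounded above and away from zero, locally in time. Initially $\zeta=1$, $v=2\arctan u_0'(X)$ and $d\xi=(1+u_0'^2)^2dx$, so $X-\xi$ is bounded.

Put $(p,q)=\zeta^{1/4}(\cos\frac v2,\sin\frac v2)$ and $r=(Up+q)/\sqrt2$. Then
\[
X_\xi=p^4,\qquad U_\xi=p^3q,\qquad p_t=\tfrac12Uq,\qquad q_t=Bp .
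\]
In particular $(e^XU)_\xi=\sqrt2e^Xp^3r$, which is our formula for $U$, and $p$ satisfies \eqref{lag}. Next,
\[
P_1+\partial_xP_1+P_2+\partial_xP_2=\int_\xi^\infty e^{X(\xi)-X(\eta)}\big(U^3p^4+\tfrac32Up^2q^2+\tfrac12pq^3\big)\,d\eta .
\]
The bracket equals $\sqrt2pr^3-\frac12e^X(e^{-X}U^3)_\eta$. So the right-hand side is
\[
\tfrac12U^3+\sqrt2\int_\xi^\infty e^{X(\xi)-X(\eta)}pr^3\,d\eta .
\]
Inserting this in $\sqrt2r_t=U_tp+Up_t+q_t$ gives the last equation of \eqref{lag}. Finally, $u_x(X)=q/p$ a.e.\ on $\{p\ne0\}$, so $r=p\,w(X)$ there. \qed

\subsection{Proof of Lemma \ref{L:jost}}\label{A2}
Since $N\ge0$, we have $|\phi_\lambda|\le\phi_{-|\lambda|}$. So it suffices to bound $\phi=\phi_{-\lambda}$ for $\lambda>0$. By monotone convergence we may restrict $z$ to a large bounded interval, provided that the bounds do not depend on this interval. Consider the non-negative quadratic form on $\R^2$
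\[
\mathcal Q_\xi(e)=e_1^2+\lambda\int_{-\infty}^\xi\big(e\wedge z(\eta)\big)^2\phi(\eta)\,d\eta .
\]
It satisfies $\phi(\xi)=\mathcal Q_\xi(z(\xi))$ and $D(-\lambda)=\mathcal Q_\infty(1,0)$. Let $\rho_*$ be a step function with finitely many jumps that vanishes near $+\infty$. Put
\[
\tilde b=b-\rho_*a,\qquad R=\mathcal Q_\xi(1,\rho_*),\qquad S=\mathcal Q_\xi(0,1).
\]
Initially $(R,S)=(1,0)$. Between the jumps of $\rho_*$,
\[
R'=\lambda\tilde b^2\phi,\qquad S'=\lambda a^2\phi,\qquad\phi\le2(a^2R+\tilde b^2S).
\]
At a jump of size $\Delta$, $S$ is continuous and $R^+\le2R^-+2\Delta^2S$. Let $(\bar R,\bar S)$ solve the same system with equalities. Its coefficients are non-negative, so $R\le\bar R$ and $S\le\bar S$. Put $y=\bar S/\bar R$. Between the jumps,
\begin{equation}\label{ric}
y'=2\lambda\,(a^4-\tilde b^4y^2),\qquad(\log\bar R)'=2\lambda\,(a^2\tilde b^2+\tilde b^4y).
\end{equation}
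At a jump, $y$ decreases and $\log\bar R$ increases by $\log(2+2\Delta^2y)$. Hence $y\le2\lambda\|P_\xi\alpha\|^2$.

Now take $\rho_*=0$. Then
\[
\log D(-\lambda)\le\log\bar R(\infty)\le2\lambda\|\gamma\|^2+4\lambda^2\|W\|_\HS^2,\qquad\phi\le2\bar R(\infty)\big(\alpha+2\lambda\|P_\xi\alpha\|^2\beta\big).
\]
It follows that $\|P_\xi\phi\|\le2\bar R(\infty)(1+2\lambda\|W\|_\HS)\|P_\xi\alpha\|$. Reversing the order of the labels and exchanging $a$ and $b$ gives in the same way $\|P_\xi^\perp\psi_\lambda\|\le C\|P_\xi^\perp\beta\|$. The quantities $\|\gamma\|$ and $\|W\|_\HS$ are bounded uniformly in time, so \eqref{jb} follows from \eqref{norms}.

By Lemma \ref{L:lax}, the kernels $A$ and $\alpha\otimes\beta$ both satisfy $\partial_t(\cdot)=[V,\cdot\,]$. Hence $N_t=[V,N]$. Recall that $\alpha\in e^\xi L^\infty$, $\gamma\in L^2\cap L^\infty$ and $\beta\in e^{-\xi}(L^1\cap L^\infty)$. So $N$ and $V$ are $C^1$ families of bounded operators on $e^\xi L^\infty$, and their transposes are such families on $e^{-\xi}(L^1\cap L^\infty)$. By induction, $(N^k\alpha)_t=VN^k\alpha$ and $(h_k)_t=-V^*h_k$. We integrate in time and sum over $k$, using \eqref{jb}. \qed

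\subsection{Proof of Lemma \ref{L:steps}}\label{A3}
Let $\xi_j\in[\eta,+\infty]$ be the smallest number such that $h_j=0$ a.e.\ on $(\xi_j,\infty)$. Then $\xi_0\ge\xi_1\ge\dots\ge\xi_k=\eta$. Put $I_j=(\xi_{j+1},\xi_j)$. For a.e.\ $\xi\in I_j$,
\[
0=h_{j+1}(\xi)=\int_\xi^\infty\big(z(\xi')\wedge z(\xi)\big)^2h_j(\xi')\,d\xi' .
\]
The set $\{\xi'>\xi:\ h_j(\xi')>0\}$ has positive measure, and $z\ne0$ a.e. So $z$ is parallel to a fixed vector a.e.\ on $I_j$. On $(\xi_0,\infty)$ we have $b=0$.

Consequently, on $(\eta,\infty)$ the function $\beta$ and every function $N^*f$ belong to the span $\mathcal S$ of the functions $|z|^2\mathbf 1_{I_j}$. If $I_j\neq\emptyset$, then $h_j$ is a non-zero multiple of $|z|^2$ on $I_j$, and it vanishes to the right of $I_j$. So the functions $P_\eta^\perp h_j$, $j<k$, span $\mathcal S$. For compactly supported $f$ we have $A_0^*f=\langle\alpha,f\rangle\beta-N^*f$, so $P_\eta^\perp A_0^*f\in\mathcal S$. These functions $f$ are dense in $L^2$ and $\mathcal S$ is finite-dimensional, which proves the lemma. \qed

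\begin{thebibliography}{99}

\bibitem{ChChLi} G. Chen, R. M. Chen and Y. Liu, \emph{Existence and uniqueness of the global conservative weak solutions for the integrable Novikov equation}, Indiana Univ. Math. J. 67 (2018); arXiv:1509.08569.

\bibitem{CLWX} R. M. Chen, W. Lian, D. Wang and R. Xu, \emph{A rigidity property for the Novikov equation and the asymptotic stability of peakons}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{ChPe} R. M. Chen and D. E. Pelinovsky, \emph{$W^{1,\infty}$ instability of $H^1$-stable peakons in the Novikov equation}, Dyn. Partial Differ. Equ. 18 (2021); arXiv:1911.08440.

\bibitem{EcTe} J. Eckhardt and G. Teschl, \emph{On the isospectral problem of the dispersionless Camassa--Holm equation}, Adv. Math. 235 (2013), 469--495.

\bibitem{GoKr} I. C. Gohberg and M. G. Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, Amer. Math. Soc., 1969.

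\bibitem{HoLuSz} A. N. W. Hone, H. Lundmark and J. Szmigielski, \emph{Explicit multipeakon solutions of Novikov's cubically nonlinear integrable Camassa--Holm type equation}, Dyn. Partial Differ. Equ. 6 (2009), 253--289.

\bibitem{HoWa} A. N. W. Hone and J. P. Wang, \emph{Integrable peakon equations with cubic nonlinearity}, J. Phys. A 41 (2008), 372002.

\bibitem{KaKr} I. S. Kac and M. G. Krein, \emph{On the spectral functions of the string}, Amer. Math. Soc. Transl. (2) 103 (1974), 19--102.

\bibitem{KaLu} M. Kardell and H. Lundmark, \emph{Peakon--antipeakon solutions of the Novikov equation}, in M. Kardell's PhD thesis, Link\"oping University, 2016.

\bibitem{KoWa} S. Kotani and S. Watanabe, \emph{Krein's spectral theory of strings and generalized diffusion processes}, Lecture Notes in Math. 923, Springer, 1982, 235--259.

\bibitem{Li1} L.-C. Li, \emph{Factorization problem on the Hilbert--Schmidt group and the Camassa--Holm equation}, Comm. Pure Appl. Math. 61 (2008); arXiv:math/0601156.

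\bibitem{Li2} L.-C. Li, \emph{Long time behaviour for a class of low-regularity solutions of the Camassa--Holm equation}, Comm. Math. Phys. 285 (2009); arXiv:0712.3229.

\bibitem{LiLiQu} X. Liu, Y. Liu and C. Qu, \emph{Stability of peakons for the Novikov equation}, J. Math. Pures Appl. 101 (2014), 172--187.

\bibitem{LuSz} H. Lundmark and J. Szmigielski, \emph{A view of the peakon world through the lens of approximation theory}, Phys. D 440 (2022); arXiv:2203.12954.

\bibitem{Mo} L. Molinet, \emph{A Liouville property with application to asymptotic stability for the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 230 (2018), 185--230.

\bibitem{No} V. Novikov, \emph{Generalizations of the Camassa--Holm equation}, J. Phys. A 42 (2009), 342002.

\bibitem{Pa1} J. M. Palacios, \emph{Asymptotic stability of peakons for the Novikov equation}, J. Differential Equations 269 (2020), 7750--7791.

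\bibitem{Pa2} J. M. Palacios, \emph{Orbital and asymptotic stability of a train of peakons for the Novikov equation}, Discrete Contin. Dyn. Syst. 41 (2021); arXiv:2004.03599.

\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Sy} W. W. Symes, \emph{The QR algorithm and scattering for the finite nonperiodic Toda lattice}, Phys. D 4 (1982), 275--280.

\bibitem{WuYi} X. Wu and Z. Yin, \emph{Global weak solutions for the Novikov equation}, J. Phys. A 44 (2011), 055202.

\end{thebibliography}
\end{document}
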